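\documentclass[11pt]{article}

\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\E}{\mathop{\mathbb E}}
\newcommand{\D}{\mathbb D}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\ind}{\mathbf 1}

\title{XOR Lemmas and Parallel Repetition\\ for Three Players under Any Promise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider three players whose inputs satisfy an arbitrary promise. We settle two questions about many independent copies of such an input. First, the XOR of $m$ copies of a fixed function has exponentially small correlation with every product of three bounded local functions, unless a single copy is already such a product over the complex numbers. Its communication complexity is therefore either $O(1)$ or $\Theta(m)$. Second, every three-player XOR game of value less than one has exponentially small value under parallel repetition. Bhangale, Braverman, Khot, Liu, and Minzer proved these statements under structural assumptions on the input distribution, and we remove the assumptions. We also show that the XOR lemma is false for five players, even when their inputs are pairwise independent.
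\end{abstract}

\section{Introduction}
\label{sec:introduction}

Consider three players who receive $x\in\Sigma$, $y\in\Gamma$, and $z\in\Phi$, respectively, where the alphabets are finite and $(x,y,z)$ is drawn from a distribution $\mu$. The support of $\mu$ is a promise on their joint input. If the players cannot perform some task perfectly on one input, we expect their success on $m$ independent inputs to be exponentially small. For two players this is well understood. For three players, the known proofs depend on the structure of the promise.

For games, Raz~\cite{Raz} proved exponential decay with two players. With more players, the general bound of Verbitsky~\cite{Verbitsky} comes from the density Hales--Jewett theorem and tends to zero extremely slowly. Dinur, Harsha, Venkat, and Yuen~\cite{DHVY} obtained exponential decay when the support is connected under changes of a single input. Girish, Holmgren, Mittal, Raz, and Zhan~\cite{GHMRZ} obtained polynomial decay for three-player games with binary inputs and outputs. Braverman, Khot, and Minzer~\cite{GHZ} proved exponential decay for the GHZ game. Bhangale, Braverman, Khot, Liu, and Minzer~\cite{BBKLM} extended this to three-player XOR games whose distribution has no nonconstant additive embedding into $\Z$. They also proved an XOR lemma for \emph{pairwise connected} distributions, in which the support of each pair of inputs is a connected bipartite graph.

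Such promises arise naturally in streaming. Braverman and Zamir~\cite{BZ} used this XOR lemma to show that the parity of a streamed permutation requires linear space. Their three players hold the entries of a permutation of $\{1,2,3\}$. As they point out, this distribution satisfies the hypothesis of the XOR lemma but violates the hypothesis of the parallel repetition theorem. It is natural to ask whether either hypothesis is needed, and whether the method extends to more players.

We show that neither hypothesis is needed for three players, and that the XOR lemma does not extend to five.

\subsection{An XOR lemma for every promise}

Let $\D$ be the closed unit disc in $\mathbb C$. A function $T:\supp(\mu)\to\D$ is \emph{embeddable} if there are $\D$-valued functions $a,b,c$ with $a(x)b(y)c(z)T(x,y,z)=1$ throughout the support. In that case, the product of any number of copies of $T$ is itself a product of three local functions. Our first result says that this is the only obstruction to an XOR lemma.

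\begin{theorem}[XOR lemma]
\label{thm:xor}
Let $\mu$ be any distribution on $\Sigma\times\Gamma\times\Phi$, and let $T:\supp(\mu)\to\D$ be nonembeddable. There is $\alpha=\alpha(\mu,T)>0$ such that
\[
\left|\E_{(x,y,z)\sim\mu^{\otimes m}}
\left[F(x)G(y)H(z)\prod_{i=1}^m T(x_i,y_i,z_i)\right]\right|
\le 2^{-\alpha m}
\]
for all $m\ge1$ and all $F:\Sigma^m\to\D$, $G:\Gamma^m\to\D$, $H:\Phi^m\to\D$.
\end{theorem}

The pairwise connected case is Theorem~2 in the full version of~\cite{BBKLM}. Our proof does not use that result or any inverse theorem. Its only analytic tool is the Cauchy--Schwarz inequality.

Theorem~\ref{thm:xor} gives a complete classification in number-in-hand communication. Fix a promise $P\subseteq\Sigma\times\Gamma\times\Phi$, a finite abelian group $A$, and a map $t:P\to A$. In the problem $\mathrm{SUM}_m(t)$, the players receive $m$ triples from $P$, each player seeing one entry of each triple. They must compute $\sum_i t(x_i,y_i,z_i)$ by writing on a common blackboard.

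\begin{corollary}[Communication dichotomy]
\label{cor:dichotomy}
If $\chi\circ t$ is embeddable for every character $\chi$ of $A$, then $\mathrm{SUM}_m(t)$ has a deterministic protocol using $O(1)$ bits. Otherwise its randomized communication complexity, with error $1/3$, is $\Theta(m)$.
\end{corollary}

The parity lower bound in~\cite{BZ} reduces from one such problem. The corollary identifies every constant-size three-party gadget that gives a linear bound in this way.

\subsection{Parallel repetition for every three-player XOR game}

An \emph{XOR game} $\mathcal G$ consists of a distribution $\mu$, a finite abelian group $A$, and a map $t:\supp(\mu)\to A$. The players answer with elements of $A$, without communicating, and win if the answers sum to $t(x,y,z)$. The value $\val(\mathcal G)$ is their best winning probability. In $\mathcal G^{\otimes m}$, they receive $m$ independent questions at once and must win all $m$ copies.

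\begin{theorem}[Parallel repetition]
\label{thm:repetition}
For every three-player XOR game $\mathcal G$ with $\val(\mathcal G)<1$, there is $\alpha=\alpha(\mathcal G)>0$ such that $\val(\mathcal G^{\otimes m})\le 2^{-\alpha m}$ for all $m\ge1$.
\end{theorem}

To our knowledge, the strongest earlier result is that of~\cite{BBKLM}, which excludes every distribution admitting integer-valued functions $f,g,h$, not all constant, with $f(x)+g(y)+h(z)=0$ on its support. This excludes all distributions that are not pairwise connected. It also excludes many that are, such as the permutations of $\{1,2,3\}$ and three-term progressions with differences in $\{0,1\}$ inside an interval.

\subsection{A counterexample with five players}

The definition of embeddability extends to any number of players, with one local function per player. The XOR lemma does not.

\begin{theorem}[Five players]
\label{thm:five}
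There are a distribution $\mu$ on five pairwise independent two-bit inputs and a nonembeddable $T:\supp(\mu)\to\{-1,1\}$ with the following property. For every $m\ge1$, the product of $m$ independent copies of $T$ has correlation $1/32$ with a product of five $\D$-valued local functions.
\end{theorem}

Adding players with constant inputs gives a counterexample for every larger number of players. We do not settle the XOR lemma for four players, or parallel repetition for three-player games with general predicates.

\paragraph{Sources of the ideas.}
Two of our operations are versions of the path trick and the merging of symbols of Bhangale, Khot, and Minzer~\cite{BKM}, whose work also uses random restrictions to change distributions. Recovering a group from a quadrangle condition is classical, and Gowers and Long~\cite{GL} developed an approximate version. Our use of commutativity is related to the symmetry argument of Green and Tao~\cite{GT} and the swap norm of~\cite{BKLM}. Manners~\cite{Manners} developed long Cauchy--Schwarz derivations for linear systems, and Bene Watts and Helton~\cite{BH} proved a related abelianization result for entangled three-player XOR games. The final step for parallel repetition follows the lifting idea of~\cite{GHZ}. The example in Theorem~\ref{thm:five} comes from the five-qubit ring state, whose nonlocality was studied by Barrett and Pironio~\cite{BP}.

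\paragraph{Organization.}
Section~\ref{sec:overview} outlines the proofs, and Section~\ref{sec:preliminaries} sets up a common language for the two main theorems. Section~\ref{sec:operations} develops the operations we use. Section~\ref{sec:groups} reduces an arbitrary promise to a group. Section~\ref{sec:completion} makes the group abelian and completes the proofs. Section~\ref{sec:five} gives the counterexample.

\section{Overview}
\label{sec:overview}

\paragraph{Enlarging a hypothetical counterexample.}
We view the promise and its target as a system of equations $f(a)+g(b)+h(c)=t$. Suppose that the system has no solution, but that the players' success on $m$ copies is not exponentially small. Two applications of Cauchy--Schwarz show that the same is true for certain signed sums of four equations. We may distribute the remaining variables of such a sum among three players in any way. This lets us add new equations to the system while keeping it a counterexample.

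Each operation loses a constant factor in the exponent. We never track these losses. Instead we apply the operations infinitely often, and ask only that no finite part of the resulting system have exponential decay.

\paragraph{From a promise to a group.}
The first operation completes a path of three equations to a cycle of four. The second makes two questions interchangeable whenever they occur together with the same pair of other questions. Closing the system under both produces an unsolvable multiplication table of a group $G$. The group may be infinite or nonabelian, but the original promise has now disappeared.

\paragraph{From a group to a cyclic group.}
A third operation replaces the product $uv$ by $gug^{-1}v$, for an element $g$ that is given to none of the players. It allows us to pass to the abelianization of $G$. The right-hand sides of the equations then describe an extension of abelian groups, which does not split because the system is unsolvable.

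For the XOR lemma, this is an extension by the circle group. Every such extension splits, a contradiction. For parallel repetition, the extension fails to split over a finite cyclic subgroup. A sumset estimate gives exponential decay for this finite subsystem, again a contradiction.

\section{Preliminaries}
\label{sec:preliminaries}

Throughout Sections~\ref{sec:preliminaries}--\ref{sec:completion}, $A$ is either a finite abelian group or the circle $\T=\mathbb R/\Z$. We write $e(s)=\exp(2\pi i s)$.

A \emph{$k$-player system} is a nonempty, finite or countable set $S$ of \emph{points} $p=(p_1,\ldots,p_k;t(p))$. Here $p_j$ is the \emph{question} of player $j$, and $t(p)\in A$ is the \emph{label}. We consider only questions that occur in some point. A function $S\to A$ is \emph{local} if it has the form $\sum_j s_j(p_j)$. The system is \emph{solvable} if $t$ is local. Two points with the same questions and different labels form a \emph{clash}.

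For $u\in A^m$, put
\[
\Psi(u)=
\begin{cases}
\ind[u=0] & \text{if $A$ is finite},\\
e(u_1+\cdots+u_m) & \text{if $A=\T$}.
\end{cases}
\]
Let $\mu$ be a finitely supported distribution on $S$, and sample $m$ points independently from it. Let $\mathbf p_j$ be the vector of questions of player $j$, and $\mathbf t$ the vector of labels. Define $V_0(\mu)=1$ and
\[
V_m(\mu)=\sup_{f_1,\ldots,f_k}
\left|\E\,\Psi\Bigl(\mathbf t-\sum_{j=1}^k f_j(\mathbf p_j)\Bigr)\right|,
\]
where the \emph{strategies} $f_j$ take values in $A^m$. For finite $A$, this is the value of the repeated game. For $A=\T$, it is the largest correlation of $e(\sum_i\mathbf t_i)$ with a product of local functions of modulus one. By convexity in each function separately, allowing $\D$-valued functions gives the same maximum.

We say that $\mu$ \emph{decays} if, for some $\alpha>0$, we have $V_m(\mu)\le2^{-\alpha m}$ for all $m$. A bound $C2^{-\alpha m}$ is enough, since $V_{rm}\ge V_m^r$. A system is \emph{slow} if no finitely supported distribution on it decays. Both main theorems will follow from the next statement.

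\begin{theorem}
\label{thm:main}
Every slow three-player system is solvable.
\end{theorem}

We record three immediate facts. Subsystems of slow systems are slow, and so are unions of increasing sequences of slow systems. Renaming questions or adding a local function to the labels preserves both slowness and solvability. Finally, a slow system has no clash: the uniform distribution on two clashing points with labels $t,t'$ has $V_m=2^{-m}$ for finite $A$, and $V_m=|(e(t)+e(t'))/2|^m$ for $A=\T$.

For parallel repetition we also need two standard results on sumsets; see~\cite[Sections~2.5 and~6.5]{TV}. All sets below are finite nonempty subsets of an abelian group.

\begin{theorem}[Balog--Szemer\'edi--Gowers]
\label{thm:bsg}
There is an absolute constant $C$ with the following property. Suppose that $|X|=|Y|=|Z|=N$, and that $x+y\in Z$ for at least $\delta N^2$ pairs $(x,y)\in X\times Y$, where $0<\delta\le1$. Put $K=(2/\delta)^C$. Then there are $X'\subseteq X$ and $Y'\subseteq Y$ with $|X'|,|Y'|\ge N/K$ and $|X'+Y'|\le K|Y'|$.
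\end{theorem}

\begin{theorem}[Pl\"unnecke]
\label{thm:plunnecke}
If $|X+Y|\le K|Y|$, then the $r$-fold sumset $X+\cdots+X$ has size at most $K^r|Y|$.
\end{theorem}

\section{Operations That Preserve Slowness}
\label{sec:operations}

We first prove three general lemmas, for any number of players. We then combine them into operations on three-player systems.

\subsection{Restriction, simulation, and doubling}

\begin{lemma}[Restriction]
\label{lem:restriction}
Let $\mu,\nu$ be finitely supported distributions on a system, with $\supp(\nu)\subseteq\supp(\mu)$. If $\nu$ decays, then $\mu$ decays.
\end{lemma}

\begin{proof}
Write $\mu=\varepsilon\nu+(1-\varepsilon)\nu'$ for some $\varepsilon>0$ and some distribution $\nu'$. Put each coordinate in a set $I$ independently with probability $\varepsilon$. Sample the points in $I$ from $\nu$ and the others from $\nu'$.

Fix the strategies, the set $I$, and the points outside $I$. The conditional expectation of $\Psi$ has modulus at most $V_{|I|}(\nu)$. For finite $A$, this follows by dropping the winning conditions outside $I$. For $A=\T$, the labels outside $I$ contribute a constant phase, and each player's answers outside $I$ contribute a local phase. Hence
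\[
V_m(\mu)\le\E\,2^{-\alpha|I|}=(1-\varepsilon+\varepsilon2^{-\alpha})^m,
\]
where $\alpha$ is the decay constant of $\nu$.
\end{proof}

\begin{lemma}[Simulation]
\label{lem:simulation}
Let $S$ be a slow $\ell$-player system and $S'$ a $k$-player system. Suppose that there are maps $\varphi:S'\to S$ and $o:\{1,\ldots,\ell\}\to\{1,\ldots,k\}$ such that $\varphi(p)_j$ depends only on $p_{o(j)}$ for each $j$, and $t(p)-t(\varphi(p))$ is local on $S'$. Then $S'$ is slow.
\end{lemma}

\begin{proof}
Let $\mu'$ be finitely supported on $S'$, and let $\mu$ be its image under $\varphi$. Given strategies for $\mu$, player $i$ of $S'$ computes the answers of all players $j$ with $o(j)=i$. That player answers with their sum, plus the $i$th local term of $t-t\circ\varphi$ in each coordinate. The argument of $\Psi$ is unchanged. Thus $V_m(\mu')\ge V_m(\mu)$, and $\mu$ does not decay.
\end{proof}

Let $J$ be a proper subset of the $k$ players of $S$. The \emph{double} of $S$ along $J$ has a point for each pair $p,p'\in S$ that agree on the questions in $J$. Its label is $t(p)-t(p')$. Its questions are $p_j$ and $p'_j$ for $j\notin J$, given to $2(k-|J|)$ separate players.

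\begin{lemma}[Doubling]
\label{lem:doubling}
Every double of a slow system is slow.
\end{lemma}

\begin{proof}
Let $\nu$ be finitely supported on the double. Choose $\mu$ uniform on a finite subset of $S$ that contains a representing pair for every point of $\supp(\nu)$. Sample $p$ from $\mu$, and then sample $p'$ from $\mu$ conditioned on agreeing with $p$ on $J$. This gives a distribution $\widetilde\mu$ on the double whose support contains $\supp(\nu)$.

Fix strategies for $m$ copies of $\mu$. Let $u$ and $u'$ be the arguments of $\Psi$ on the first and second vectors of points. They are independent and identically distributed given the questions $\mathbf p_J$ of the players in $J$. By Cauchy--Schwarz,
\[
|\E\Psi(u)|^2\le\E\bigl|\E[\Psi(u)\mid\mathbf p_J]\bigr|^2\le\E\Psi(u-u').
\]
The last step is an equality for $A=\T$. For finite $A$, it holds because $u=u'=0$ implies $u-u'=0$.

The answers of the players in $J$ cancel in $u-u'$, and the remaining answers form strategies for the double. Therefore $V_m(\mu)^2\le V_m(\widetilde\mu)$. If $\nu$ decayed, then $\widetilde\mu$ would decay by Lemma~\ref{lem:restriction}, and so would $\mu$. This is impossible.
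\end{proof}

\subsection{Squares}

From now on, $S$ has three players. Fix a player $i$ and sets $J,J'\subseteq\{1,2,3\}\setminus\{i\}$ with $|J|+|J'|\le2$. A \emph{square of type $(i,J,J')$} consists of points $p^1,p^2,p^3,p^4\in S$, not necessarily distinct, such that
\[
p^1_i=p^2_i,\qquad p^3_i=p^4_i,\qquad
p^1_j=p^4_j\ \ (j\in J),\qquad p^2_j=p^3_j\ \ (j\in J').
\]
Its \emph{open questions} are the entries $p^r_j$ that appear in none of these equations. Its label is $t(p^1)-t(p^2)+t(p^3)-t(p^4)$.

The squares of a given type form a system, with one player for each open question. It is obtained by doubling twice: first along $i$, and then by pairing $(p^1,p^2)$ with $(p^4,p^3)$. If $S$ is slow, this system is slow by Lemma~\ref{lem:doubling}.

In the next two constructions, $\rho(a)$ denotes a fixed point of $S$ containing the question $a$. Its questions and label are all functions of $a$.

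A \emph{zigzag} is a triple of points, not necessarily distinct, of the form
\begin{equation}
\label{eq:zigzag}
(a,b,c_1;t_1),\qquad(a',b,c_2;t_2),\qquad(a',b',c_3;t_3).
\end{equation}

\begin{lemma}[Completion]
\label{lem:completion}
Let $S$ be slow. Introduce a new third question $[c_1,c_2,c_3]$ for each triple of third questions. For every zigzag~\eqref{eq:zigzag}, add the point
\[
(a,b',[c_1,c_2,c_3];\ t_1-t_2+t_3).
\]
The resulting system is slow.
\end{lemma}

\begin{proof}
Map the new point to the square of type $(1,\emptyset,\{2\})$ given by
\[
p^1=(a',b',c_3;t_3),\quad p^2=(a',b,c_2;t_2),\quad
p^3=(a,b,c_1;t_1),\quad p^4=\rho(a).
\]
If several zigzags give the same point, choose any one of them. Map an old point $p$ with first question $a$ to $(p,p,p,\rho(a))$.

Assign the open questions of $p^4$ to player 1, the question $p^1_2$ to player 2, and $p^1_3,p^2_3,p^3_3$ to player 3. Each is determined by its owner's question. The labels differ by the local term $t(\rho(a))$, so Lemma~\ref{lem:simulation} applies.
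\end{proof}

\begin{lemma}[Exchange]
\label{lem:exchange}
Let $S$ be slow. For all points $(a,b,c;t)$, $(a,b,c';t')$, and $(a',b',c';t'')$ of $S$, add the point
\[
(a',b',c;\ t-t'+t'').
\]
The resulting system is slow.
\end{lemma}

\begin{proof}
Every old point also has this form, by taking the three points equal. Use the square of type $(3,\emptyset,\{1,2\})$ given by
\[
p^1=(a',b',c';t''),\quad p^2=(a,b,c';t'),\quad
p^3=(a,b,c;t),\quad p^4=\rho(c).
\]
The open questions of $p^1$ go to players 1 and 2, and those of $p^4$ go to player 3. The labels differ by $t(\rho(c))$. Apply Lemma~\ref{lem:simulation}.
\end{proof}

Both operations distinguish the third player. By symmetry, we may perform them with any player in that role.

\section{From a Promise to a Group}
\label{sec:groups}

Let $G$ be a finite or countable group, and let $\tau:G\times G\to A$ satisfy $\tau(u,1)=\tau(1,u)=0$ for all $u$. The corresponding \emph{group system} is
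\[
S(G,\tau)=\{(u,v,uv;\tau(u,v)):u,v\in G\}.
\]
The condition on $\tau$ is only a normalization. It can always be arranged by subtracting the local function $\tau(u,1)+\tau(1,v)-\tau(1,1)$. In this section we prove the following reduction.

\begin{proposition}
\label{prop:group}
If there is a slow unsolvable three-player system, then there is a slow unsolvable group system.
\end{proposition}

\subsection{Saturating a system}

Two questions of the same player are \emph{twins} if they occur in two points that agree on the other two questions. A system is \emph{Latin} if any two questions of a point determine that point, including its label.

\begin{lemma}
\label{lem:twins}
Suppose that $S$ is slow and closed under exchange for all three players. Then being twins is an equivalence relation. Choose one representative from each class, and let $\overline S$ consist of the points whose questions are all representatives. Then:
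\begin{enumerate}
\item Replacing a question $c$ by its representative, and adding a shift $s(c)$ that depends only on $c$ to the label, takes points of $S$ to points of $S$.
\item The system $\overline S$ is slow and Latin. If it is solvable, then so is $S$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $(a,b,c;t)$ and $(a,b,c';t')$ are points. Closure under exchange allows us to replace $c'$ by $c$ in any point, adding $t-t'$ to its label. This proves transitivity of the twin relation and the first assertion. Reflexivity and symmetry are immediate.

Two points of $\overline S$ that agree on two questions have twin remaining questions, which must be equal. Their labels are equal because $S$ has no clash. Thus $\overline S$ is Latin, and it is slow as a subsystem of $S$.

Replacing all three questions by their representatives maps $S$ into $\overline S$ and changes labels by a local function. Any solution of $\overline S$ therefore gives a solution of $S$.
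\end{proof}

Call a Latin system \emph{saturated} if it has the following property, with each of the three players in the distinguished role. For every zigzag~\eqref{eq:zigzag}, there is a fourth point $(a,b',c_4;t_4)$. Moreover, both $c_4$ and $t_1-t_2+t_3-t_4$ depend only on $(c_1,c_2,c_3)$.

\begin{lemma}
\label{lem:saturation}
If there is a slow unsolvable three-player system, then there is one that is saturated.
\end{lemma}

\begin{proof}
Apply completion and exchange for each of the three players, and repeat these six operations indefinitely. The union $S_\infty$ is countable and slow. It is unsolvable because it contains the original system. It is closed under exchange because any three of its points are present at some finite stage. By Lemma~\ref{lem:twins}, the subsystem $\overline S_\infty$ is slow, Latin, and unsolvable.

Take two zigzags of $\overline S_\infty$, possibly equal, with the same triple $(c_1,c_2,c_3)$. Some completion step acts on both, and gives them fourth points with a common third question $c$. Replace $c$ by its representative $c_4$. This gives fourth points in $\overline S_\infty$, and for both zigzags we have $t_1-t_2+t_3-t_4=-s(c)$. Fourth points are unique in a Latin system, so the required property follows. The other two roles are symmetric.
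\end{proof}

\subsection{Passing to one component}

For a set $I$ of players, join two points if they share the question of some player in $I$. The resulting connected components are the \emph{$I$-components}. A system is \emph{connected} if it has just one $\{1,2,3\}$-component. The \emph{pair graph} of two players is the bipartite graph joining questions that occur together in a point.

In a saturated system, the ends of every three-edge walk in a pair graph are adjacent. Hence every component of a pair graph is complete bipartite. Also, every $I$-component with $|I|\ge2$ is itself saturated. Indeed, the fourth point of a zigzag shares the questions of two players with the zigzag, and one of these players belongs to $I$.

\begin{lemma}
\label{lem:component}
Let $S$ be saturated and connected. If one of its $\{1,2\}$-components is solvable, then $S$ is solvable.
\end{lemma}

\begin{proof}
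Let $f_0,g_0,h$ solve a component $C_0$. Call a $\{1,2\}$-component \emph{good} if all its third questions occur in $C_0$, and $t-h(c)$ has the form $f(a)+g(b)$ on it. We show that a component $C'$ is good whenever it shares a third question with a good component $C$.

We omit labels from the notation for points. Choose $(a,b,c)\in C'$ and $(a_0,b_0,c)\in C$, and let $(a',b',c')$ be any point of $C'$. Since $C'$ is complete in the first two questions, it has points $(a,b',c_1)$ and $(a',b,c_2)$.

The walk $a_0,c,a,c_1$ in the pair graph of players 1 and 3 gives a point $(a_0,b_0',c_1)$. The walk $b_0,c,b,c_2$ in the pair graph of players 2 and 3 gives a point $(a_0',b_0,c_2)$. Both points lie in $C$. We now have two zigzags with the same third questions:
\[
\begin{array}{llll}
(a',b,c_2),&(a,b,c),&(a,b',c_1)&\quad\text{in }C',\\[2pt]
(a_0',b_0,c_2),&(a_0,b_0,c),&(a_0,b_0',c_1)&\quad\text{in }C.
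\end{array}
\]
The fourth point of the first is $(a',b',c')$. By saturation, the fourth point of the second is $(a_0',b_0',c')$, so $c'$ occurs in $C$ and hence in $C_0$.

Saturation also shows that the two quadruples have equal alternating sums of labels. They therefore have equal alternating sums of $t-h$. The sum in $C$ is zero because $C$ is good. Writing $d(\cdot,\cdot)$ for $t-h$ on $C'$ as a function of the first two questions, we obtain
\[
d(a',b')=d(a',b)+d(a,b')-d(a,b).
\]
Since $a,b$ are fixed, $C'$ is good.

By connectivity, every $\{1,2\}$-component is good. Distinct components have disjoint sets of first questions and disjoint sets of second questions. Their functions $f,g$ thus combine with $h$ to solve $S$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:group}]
By Lemma~\ref{lem:saturation}, we may start with a saturated slow unsolvable system. One of its $\{1,2,3\}$-components is unsolvable, so we may assume that it is connected.

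Pass to a $\{1,2\}$-component, then to a $\{2,3\}$-component of that system, and then to a $\{1,3\}$-component of the result. Each system is slow, saturated, and connected. Each is unsolvable by Lemma~\ref{lem:component} and symmetry.

Each step makes one pair graph complete. It keeps exactly the points whose question for one of the two players involved lies in a certain set, and we may describe it using either player. Any pair graph completed earlier involves one of these players, and so remains complete. The final system is therefore a Latin square: any two questions extend to exactly one point.

Fix a point with questions $(a_0,b_0,c_0)$, and let $G$ be the set of third questions. Rename each first question $a$ by the third question that accompanies $(a,b_0)$. Rename each second question $b$ by the third question that accompanies $(a_0,b)$. The points now have questions $(u,v,uv)$ for a binary operation on $G$. This operation has identity $1=c_0$ and unique left and right division.

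For $u,v,w\in G$, consider the two zigzags whose first two questions are
\begin{equation}
\label{eq:assoc}
(u,v),\ (1,v),\ (1,vw)
\qquad\text{and}\qquad
(uv,1),\ (v,1),\ (v,w).
\end{equation}
Both have third questions $(uv,v,vw)$. Their fourth points have third questions $u(vw)$ and $(uv)w$, which are equal by saturation. Thus $G$ is a group. Normalizing the labels completes the proof.
\end{proof}

\section{Abelian Groups and Exponential Decay}
\label{sec:completion}

We next show that the group in Proposition~\ref{prop:group} can be taken abelian. We then rule out the remaining systems and deduce the main results.

\subsection{Making the group abelian}

\begin{lemma}
\label{lem:cocycle}
If $S(G,\tau)$ is slow, then for all $u,v,w\in G$,
\begin{equation}
\label{eq:cocycle}
\tau(u,v)+\tau(uv,w)=\tau(v,w)+\tau(u,vw).
\end{equation}
\end{lemma}

\begin{proof}
Completion of the two zigzags in~\eqref{eq:assoc} gives points $(u,vw,c^*;\tau(u,v))$ and $(uv,w,c^*;\tau(v,w))$, with the same new question $c^*$. We also have the point $(u,vw,uvw;\tau(u,vw))$. Exchange then gives
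\[
\bigl(uv,w,uvw;\ \tau(u,vw)-\tau(u,v)+\tau(v,w)\bigr).
\]
The enlarged system is slow and so has no clash. This label must therefore equal $\tau(uv,w)$.
\end{proof}

\begin{lemma}[Conjugation]
\label{lem:conjugation}
Let $S(G,\tau)$ be slow. The system of all points
\begin{equation}
\label{eq:conjugation}
\bigl(u,\ v,\ gug^{-1}v;\ \ \tau(g,u)-\tau(gug^{-1}v,v^{-1}g)+\tau(v,v^{-1}g)\bigr),
\qquad u,v,g\in G,
\end{equation}
is slow and contains $S(G,\tau)$. If $G$ is abelian, then $\tau$ is symmetric.
\end{lemma}

\begin{proof}
Consider the four points of $S(G,\tau)$ with questions
\[
\begin{array}{ll}
p^1=(g,\ u,\ gu),&\qquad p^2=(gug^{-1}v,\ v^{-1}g,\ gu),\\[2pt]
p^4=(g,\ 1,\ g),&\qquad p^3=(v,\ v^{-1}g,\ g).
\end{array}
\]
They form a square of type $(3,\{1\},\{2\})$ whose label is the one in~\eqref{eq:conjugation}. Its open questions are
\[
p^1_2=u,\qquad p^3_1=v,\qquad p^2_1=gug^{-1}v,\qquad p^4_2=1.
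\]
Assign the first three to players 1, 2, and 3, and the constant one to any player. Lemma~\ref{lem:simulation} shows that the new system is slow.

For $g=1$, the label is $\tau(v,v^{-1})-\tau(uv,v^{-1})$. This equals $\tau(u,v)$ by~\eqref{eq:cocycle} with $w=v^{-1}$. Hence the new system contains the old one.

If $G$ is abelian, taking $v=1$ gives the point $(u,1,u;\tau(g,u)-\tau(u,g))$. The system also contains $(u,1,u;0)$ and has no clash, so $\tau(g,u)=\tau(u,g)$.
\end{proof}

\begin{proposition}
\label{prop:abelian}
If there is a slow unsolvable group system, then there is one over a finitely generated abelian group.
\end{proposition}

\begin{proof}
Let $S(G,\tau)$ be slow and unsolvable, and let $N$ be the commutator subgroup of $G$. Close the system~\eqref{eq:conjugation} under exchange for all three players. The resulting system $S'$ is slow and unsolvable.

We claim that the twin classes of each player are exactly the cosets of $N$. The questions $(a,b,c)$ of every point in~\eqref{eq:conjugation} satisfy $ab=c$ in $G/N$, and exchange preserves this condition. Thus twins lie in the same coset.

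Conversely, the points with questions $(u,v,uv)$ and $(u,v,gug^{-1}v)$ show that the third questions $c$ and $gug^{-1}u^{-1}c$ are twins, for all $c,g,u$. By transitivity, any two third questions in the same coset are twins. Exchange now shows that every triple $(a,b,c)$ with $ab=c$ in $G/N$ occurs in $S'$. It follows that first questions in the same coset are twins, and likewise second questions. This proves the claim.

By Lemma~\ref{lem:twins}, choosing representatives and normalizing the labels gives a slow unsolvable group system over $G/N$. Since $A$ is compact and each equation is a closed condition, some finite subsystem is already unsolvable. Restrict to the subgroup generated by its questions.
\end{proof}

\subsection{Extensions that do not split}

Let $S(H,\tau)$ be slow, with $H$ abelian and written additively. By Lemmas~\ref{lem:cocycle} and~\ref{lem:conjugation}, the operation
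\[
(u,s)+(v,s')=(u+v,\ s+s'+\tau(u,v))
\]
makes $\widehat H=H\times A$ an abelian group. We identify $A$ with the subgroup $\{0\}\times A$. A \emph{lift} of $u\in H$ is an element $(u,s)$ of $\widehat H$. If $u$ has finite order $q$, then $q$ times any lift of $u$ belongs to $A$.

\begin{lemma}
\label{lem:lift}
Let $S(H,\tau)$ be slow, with $H$ abelian. Every $u\in H$ of finite order $q$ has a lift $\widehat u$ with $q\widehat u=0$.
\end{lemma}

\begin{proof}
Let $U=\langle u\rangle$. Define a homomorphism $\theta:U\to A/qA$ by $\theta(v)=q\widehat v+qA$, where $\widehat v$ is any lift of $v$. If $\theta=0$, then a lift of $u$ satisfies $q\widehat u=qs$ for some $s\in A$, and $\widehat u-s$ is the required lift. This covers $A=\T$, since $q\T=\T$.

Suppose that $A$ is finite and $\theta\ne0$. We show that the uniform distribution on the subsystem over $U$ decays, contradicting slowness. Let $f,g,h:U^m\to A^m$ be strategies that win with probability $\delta>0$. In $\widehat H^m$, define
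\[
X=\{(x,-f(x))\},\qquad Y=\{(y,-g(y))\},\qquad Z=\{(z,h(z))\},
\]
where $x,y,z$ range over $U^m$. Each set has size $n=q^m$. The players win on $(x,y,x+y)$ exactly when $(x,-f(x))+(y,-g(y))\in Z$.

Take $X'$ and $K=(2/\delta)^C$ from Theorem~\ref{thm:bsg}, so that $|X'|\ge n/K$. By Theorem~\ref{thm:plunnecke}, the $(q+1)$-fold sumset of $X'$ has size at most $K^{q+1}n$.

Let $D=\{q\xi:\xi\in X'\}\subseteq A^m$. The set $X'+D$ lies in this sumset. It has size exactly $|X'||D|$, because distinct elements of $X'$ have distinct projections to $U^m$. Therefore
\[
|D|\le K^{q+2}.
\]
On the other hand, if $\xi\in X'$ projects to $x$, then $q\xi$ determines $\theta(x_i)$ for every $i$. The kernel of $\theta$ has size at most $q/2$. Thus at most $(q/2)^m$ elements of $X'$ have any given multiple $q\xi$, and
\[
|D|\ge\frac{|X'|}{(q/2)^m}\ge\frac{2^m}{K}.
\]
Together these give $2^m\le K^{q+3}$, or $\delta\le2\cdot2^{-m/(C(q+3))}$. This is the claimed decay.
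\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that some slow three-player system is unsolvable. Propositions~\ref{prop:group} and~\ref{prop:abelian} give a slow unsolvable system $S(H,\tau)$ with $H$ finitely generated and abelian.

Write $H$ as a direct sum of cyclic groups. Lift each generator of infinite order arbitrarily, and lift each generator of finite order by Lemma~\ref{lem:lift}. These choices extend to a homomorphism $H\to\widehat H$ of the form $u\mapsto(u,\sigma(u))$. Consequently,
\[
\tau(u,v)=\sigma(u+v)-\sigma(u)-\sigma(v).
\]
So $S(H,\tau)$ is solvable, a contradiction.
\end{proof}

\subsection{Completing the proofs}

Let $\mu$ have full support on a finite unsolvable three-player system. By Theorem~\ref{thm:main}, some distribution on this system decays. By Lemma~\ref{lem:restriction}, $\mu$ itself decays.

\begin{proof}[Proof of Theorem~\ref{thm:repetition}]
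The questions and targets of $\mathcal G$ form a finite system over $A$. It is unsolvable because $\val(\mathcal G)<1$. Hence $\val(\mathcal G^{\otimes m})=V_m(\mu)$ decays exponentially.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:xor}]
If $|T|<1$ at some point of the support, the correlation is at most $(\E|T|)^m$ and we are done. Otherwise write $T=e(t)$, with $t$ taking values in $\T$. A solution $t=f+g+h$ would give the embedding $e(-f),e(-g),e(-h)$. The system is therefore unsolvable, and the correlation is at most $V_m(\mu)\le2^{-\alpha m}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:dichotomy}]
Let $s\in A$ be the required sum. If $\chi\circ t$ is embeddable, then $\chi(s)$ is a product of three unit complex numbers, one known to each player. It is also an $|A|$th root of unity, so a constant number of bits of each factor determines it. Doing this for all characters determines $s$.

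Otherwise fix $\chi$ with $\chi\circ t$ nonembeddable, and let $\mu$ be uniform on $P$. Consider a protocol of error at most $1/3$ that writes at most $L$ bits, including its output $o$. For fixed coins, the indicator of each transcript is a product of three local indicators, and there are at most $2^L$ transcripts. Apply Theorem~\ref{thm:xor} to each transcript and average over the coins. This gives
\[
\frac13\le\operatorname{Re}\E\bigl[\chi(s)\overline{\chi(o)}\bigr]\le2^{L-\alpha m}.
\]
Thus $L=\Omega(m)$. Sending all inputs gives the matching upper bound.
\end{proof}

\section{The XOR Lemma Fails for Five Players}
\label{sec:five}

Choose $v\in\F_2^5$ uniformly, with coordinates indexed modulo five. Player $j$ receives the two bits
\[
v_j\qquad\text{and}\qquad w_j=v_{j-1}+v_{j+1}.
\]
Define $Q(v)=\sum_jv_jv_{j+1}\in\F_2$ and $T=(-1)^{Q(v)}$.

The inputs are pairwise independent. By rotation, it suffices to check players $0,1$ and players $0,2$. The four linear forms they receive are $v_0,v_4+v_1,v_1,v_0+v_2$ in the first case and $v_0,v_4+v_1,v_2,v_1+v_3$ in the second. Both lists are linearly independent. The next two lemmas complete the proof of Theorem~\ref{thm:five}.

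\begin{lemma}
The function $T$ is nonembeddable.
\end{lemma}

\begin{proof}
The functions in an embedding must have modulus one. Hence an embedding would give $\phi_j:\{0,1\}^2\to\T$ with
\[
\sum_j\phi_j(v_j,w_j)=\frac12\sum_jv_jv_{j+1}\pmod1.
\]
Regard the bits as integers, so that $w_j=v_{j-1}+v_{j+1}-2v_{j-1}v_{j+1}$. Every $\T$-valued function on a Boolean cube has a unique multilinear expansion with coefficients in $\T$. Let $\delta_j$ be the coefficient of the product of the two arguments in $\phi_j$.

Comparing the coefficients of $v_{j-1}v_jv_{j+1}$ gives $2\delta_j=0$. Comparing the coefficients of $v_jv_{j+1}$ gives $\delta_j+\delta_{j+1}=1/2$. Summing the latter equation over the five values of $j$ yields $0=2\sum_j\delta_j=1/2$ in $\T$, a contradiction.
\end{proof}

\begin{lemma}
For every $m\ge1$, there are five $\D$-valued local functions whose product has correlation $1/32$ with the product of $m$ independent copies of $T$.
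\end{lemma}

\begin{proof}
Let $v^1,\ldots,v^m$ be the copies, with associated bits $w^i_j$. For any two of them,
\[
Q(v^i+v^{i'})=Q(v^i)+Q(v^{i'})+\sum_jv^i_jw^{i'}_j.
\]
The last term is bilinear, and its $j$th summand is known to player $j$. That player can therefore compute the two bits
\[
s_j=\sum_iv^i_j,\qquad r_j=\sum_{i<i'}v^i_jw^{i'}_j.
\]
With $s=(s_0,\ldots,s_4)$, repeated use of the identity gives
\[
\sum_iQ(v^i)=Q(s)+\sum_jr_j.
\]
Let player $j$ use the function $F_j=\ind[s_j=0](-1)^{r_j}$. Then
\[
\prod_jF_j\cdot\prod_i(-1)^{Q(v^i)}=\ind[s=0].
\]
Since $s$ is uniform in $\F_2^5$, the expectation is $1/32$.
\end{proof}

The same identity gives a ten-bit protocol for the XOR of any number of copies: each player announces $s_j$ and $r_j$. Thus the criterion in Corollary~\ref{cor:dichotomy} also fails for five players.

\end{document}
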